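\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb{A}}\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\T}{\mathbb{T}}
\newcommand{\Ql}{\overline{\Q}_l}\newcommand{\Fl}{\overline{\mathbb{F}}_l}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\gz}{\mathfrak{z}}\newcommand{\gm}{\mathfrak{m}}
\newcommand{\good}{\mathrm{good}}\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Fss}{\textup{F-ss}}
\DeclareMathOperator{\WD}{WD}\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
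\DeclareMathOperator{\HT}{HT}\DeclareMathOperator{\tr}{tr}
\newtheorem{ithm}{Theorem}\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Local-global compatibility for $l=p$ and torsion classes.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local-global compatibility at places dividing $l$, up to a nilpotent
ideal of bounded exponent, for the Galois determinants attached to the
integral and torsion cohomology of $GL_n$ over a CM field $F$. We assume no
self-duality, and nothing about the residual representation, which may be
reducible and need not be generic. We require only that $l$ split in an
imaginary quadratic subfield of $F$, and that $F^+$ have more than one place
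above $l$.
\end{abstract}
\maketitle

\section*{Introduction.}

The purpose of this paper is to prove the following theorem, whose precise
form is Theorem \ref{main}.

\begin{ithm}\label{thma}
Let $F$ be an imaginary CM field and $v|l$ a place of $F$. Suppose that $l$
splits in an imaginary quadratic subfield of $F$, and that $F^+$ has more than
one place above $l$. Let $X_K$ be a locally symmetric space for $GL_n/F$ of
neat level, let $\cV$ be an $l$-adic coefficient lattice which is locally
algebraic at $v$, and let $T$ be the Hecke algebra of $H^*(X_K,\cV/l^m)$, where
$1\le m\le\infty$. Then there is an ideal $I\subset T$, nilpotent of exponent
bounded in terms of $n$ and $[F:\Q]$, such that the Galois determinant with
values in $T/I$ is compatible with the local Langlands correspondence at $v$.
\end{ithm}

Compatibility means that the Galois action and the Hecke operators at $v$
satisfy in $T/I$ all the identities which they satisfy for characteristic zero
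pairs $(\rho,\pi)$ of the given weight and type, with $\rho$ de Rham and
\[\imath\WD(\rho)^{\Fss}\prec\rec(\imath\pi\otimes|\det|^{(1-n)/2}).\]
In the residually irreducible case this places the local Galois representation
on the appropriate potentially semistable or crystalline deformation ring of
\cite{Kis}. One cannot ask for equality of monodromy operators, since a
semistable representation can be congruent to a crystalline one.

For regular algebraic, essentially (conjugate) self-dual cusp forms, the
relation $\prec$ is the theorem of Barnet-Lamb, Gee, Geraghty and Taylor
\cite{BLGGT}. They obtained an isomorphism in Shin-regular weight, and Caraiani
\cite{Car} did so in all weights. A'Campo, Hevesi, Thorne and Whitmore
\cite{AHTW} have recently proved the semisimplified statement for all regular
algebraic cusp forms over CM fields. Their theorem is the specialisation of
Theorem \ref{thma} to cuspidal points of characteristic zero (Corollary
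\ref{charzero}); we do not use it.

For torsion classes, the determinant was constructed by Scholze \cite{Sch}.
Compatibility at $v|l$, which is needed for automorphy lifting without
self-duality, was proved in increasing generality in \cite{ACC}, \cite{AC},
\cite{CN} and \cite{Hev}. The closest results are those of Caraiani--Newton
\cite{CN} in the crystalline case and Hevesi \cite{Hev} in the potentially
semistable case. They assume that the residual representation is absolutely
irreducible and decomposed generic. They also assume that, after removing the
place below $v$ and one other, the $l$-adic places of $F^+$ still have total
degree at least $[F^+:\Q]/2$. Theorem \ref{thma} removes both residual
hypotheses, and replaces the last condition by the existence of a second place.

One expects the theorem to hold for every CM field, and we have not proved
this. In particular the torsion cohomology over an imaginary quadratic field is
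not covered. The second place is used only in the inequality \eqref{link}.

As in the earlier work, we find the cohomology of $X_K$ in the boundary of a
unitary Shimura variety, and lift it to cohomology which is ordinary at $v$
for a maximal parabolic subgroup. There are three new steps.

The first replaces the generic vanishing theorem of \cite{CS} and \cite{Kos}.
We localise at an eigenvalue of Frobenius at an auxiliary prime $p$, as well as
at a system of Hecke eigenvalues. On a non-ordinary Newton stratum the two
satisfy a multiplicative relation, and after twisting by a character our
boundary classes violate all such relations. The proof refines Koshikawa's
argument \cite{Kos}.

The second replaces degree shifting. We use a group of signature $(n,n+N_0)$
with $N_0$ large, in place of $U(n,n)$. At a suitable infinite level, the links
of the boundary strata then have cohomological dimension smaller than the
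codimensions of the strata. (Estimates of a similar spirit appear in
\cite{CGH}.) The third step applies this on every stratum, and shows that all
the relevant cohomology of $X_K$, Eisenstein or not, injects into that of the
Shimura variety.

The use of ordinary parts to isolate the local representation, and the way it
is lifted, come from \cite{CN}. The use of types and the Bernstein centre in
this setting comes from \cite{Hev}.

\subsection*{Notation and terminology.}
We normalise $\Art$, $\rec$, $\WD$ and Hodge--Tate numbers as in \cite{BLGGT}.
Thus Frobenius elements are geometric, and the cyclotomic character
$\epsilon_l$ has Hodge--Tate number $-1$. We fix $\imath:\Ql\cong\C$ and
suppress it. For a representation $\pi$ of $GL_n$ over a local field we put
$\rec^T(\pi)=\rec(\pi\otimes|\det|^{(1-n)/2})$. The relation $\prec$ is that of
\cite[\S1]{BLGGT}: the semisimplifications agree and, for each class of
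irreducible Weil representations up to unramified twist, the partition given by
monodromy on the left is dominated by that on the right.

We let $\cO$ be the ring of integers in a sufficiently large finite extension
of $\Q_l$. Determinants are those of \cite{Ch1}. The kernel $\ker D$ of a
determinant consists of the $x$ with $D(1+x'x)=1$ for all $x'$, after any
extension of scalars. It is a two-sided ideal through which $D$ factors, and it
contains the Cayley--Hamilton relations.

\section{Automorphic Galois determinants}

Let $F$ be an imaginary CM field, $g=[F^+:\Q]$ and $v|l$. Let
$K=\prod K_u\subset GL_n(\widehat{\cO}_F)$ be a neat open subgroup, and put
\[X_K=GL_n(F)\backslash GL_n(\A_F)/KK_\infty\mathbb{R}_{>0}.\]
This is an orientable manifold of dimension $gn^2-1$. Let $S$ be a finite set
of rational primes, containing $l$ and the primes ramified in $F$, outside which
$K$ is maximal. Let $\T^S$ be the spherical Hecke algebra over $\cO$ away from
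$S$. For $u\nmid S$ let $P_u(X)\in\T^S[X]$ be the polynomial which specialises
to the characteristic polynomial of $\Frob_u$ on $\rec^T(\pi_u)$.

Let $\Xi_a$ be the algebraic representation of $GL_n(F_v)$ of highest weight
$a=(a_{\tau,i})$, where $\tau:F_v\hookrightarrow\Ql$, and put
$|a|=\sum a_{\tau,i}$. Let $\sigma$ be a smooth finite-dimensional
representation of $K_v$, and $\cV_v$ a $K_v$-stable $\cO$-lattice in
$\Xi_a\otimes\sigma$. Let $\cV^v$ be any finite free $\cO$-module with a
continuous action of $\prod_{u|l,u\ne v}K_u$. Put $\cV=\cV_v\otimes\cV^v$, and
read $\cV/l^\infty$ as $\cV$.

Let $\cH(\cV_v)$ be the algebra of compactly supported $K_v$-biequivariant
functions $GL_n(F_v)\to\operatorname{End}(\cV_v)$. Let $\gz$ be the subalgebra
of elements which, after inverting $l$, come from the Bernstein centre. It
contains the unit $U$ supported on $lK_v$ whose value at $l$ is the identity.
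The algebra $\T^S\otimes\gz$ acts on $H^*(X_K,\cV/l^m)$ and on
$H^*_c(X_K,\cV/l^m)$.

Let $\cP$ be the set of pairs $(\rho,\pi)$ such that
\begin{itemize}
\item $\rho:G_{F_v}\to GL_n(\Ql)$ is de Rham, with
$\HT_\tau(\rho)=\{a_{\tau,i}+n-i\}_i$;
\item $\pi$ is an irreducible smooth representation of $GL_n(F_v)$ with
$(\pi\otimes\sigma)^{K_v}\neq0$;
\item $\WD(\rho)^{\Fss}\prec\rec^T(\pi)$.
\end{itemize}
Such a $\pi$ gives a character $z\mapsto z(\pi)$ of $\gz$. Fix
$\Phi\in W_{F_v}$ with $\Art^{-1}(\Phi)=l$. Comparing determinants gives
\begin{equation}\label{det}
\det\rho(\Phi)=l^{-|a|}\omega_\pi(l)=U(\pi)\qquad\text{for }(\rho,\pi)\in\cP,
\end{equation}
where $\omega_\pi$ is the central character.

\begin{defn}\label{compat}
Let $A$ be a local quotient of $\T^S\otimes\gz$ which is finite over $\cO$ and
has the same residue field. We call $A$ \emph{compatible at $v$} if there is a
continuous $n$-dimensional determinant $D$ of $G_{F,S}$ over $A$, with
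$D(X-\Frob_u)=P_u(X)$ for $u\nmid S$, having the following properties.
\begin{enumerate}
\item[(a)] Every element of $\cO[[G_{F_v}]]$ which kills all the $\rho$
occurring in $\cP$ maps into $\ker D$.
\item[(b)] Let $R_v$ be the universal deformation ring of the determinant
$\overline D|_{G_{F_v}}$. The map $R_v\otimes\gz\to A$ kills every element which
vanishes at all the $\Ql$-points given by pairs in $\cP$.
\item[(c)] Suppose that $\overline D$ is absolutely irreducible, and let $\rho_A$
be any representation over $A$ with determinant $D$. The map from the framed
deformation ring to $A$ which classifies $\rho_A|_{G_{F_v}}$ kills every element
which vanishes at all the lifts occurring in $\cP$.
\end{enumerate}
A general quotient, finite over $\cO$, is compatible at $v$ if its local factors
are, after enlarging $\cO$.
\end{defn}

For example, if $K_v=GL_n(\cO_{F_v})$ and $\sigma$ is trivial, then (c) says
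that $\rho_A|_{G_{F_v}}$ factors through the crystalline deformation ring of
weight $a$. Compatibility passes to quotients. By Chebotarev's theorem, it also
passes to a quotient which embeds in a product of compatible ones.

\begin{thm}\label{main}
There is an integer $\delta$, depending only on $n$ and $[F:\Q]$, with the
following property. Suppose that $l$ splits in an imaginary quadratic field
$F_0\subset F$, and that $F^+$ has more than one place above $l$. Let
$1\le m\le\infty$, and let $T$ be the image of $\T^S\otimes\gz$ in the
endomorphisms of $H^*(X_K,\cV/l^m)$ or of $H^*_c(X_K,\cV/l^m)$. Then $T$ has an
ideal $I$ such that $I^\delta=0$ and $T/I$ is compatible at $v$.
\end{thm}

We will use the theorem of Scholze \cite[Theorem V.4.1]{Sch} that a determinant
$D$ with the correct characteristic polynomials exists over $T/I_0$, for an
ideal $I_0$ whose exponent of nilpotence is bounded in terms of $n$ and
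$[F:\Q]$. This is unconditional for our $F$ and $S$. General coefficients reduce
to constant ones by the Hochschild--Serre spectral sequence, and compact
supports are handled by Poincar\'e duality.

In characteristic zero we recover the theorem of \cite{AHTW}, which contains
the first assertion of the main theorem of \cite{BLGGT}.

\begin{cor}\label{charzero}
Let $F$ be any CM or totally real field, $\Pi$ a regular algebraic cuspidal
automorphic representation of $GL_n(\A_F)$, and $v|l$. Then
$r_{l,\imath}(\Pi)|_{G_{F_v}}$ is de Rham with the expected Hodge--Tate numbers,
and $\WD(r_{l,\imath}(\Pi)|_{G_{F_v}})^{\Fss}\prec\rec^T(\Pi_v)$.
\end{cor}

\begin{proof}
A soluble base change in which $v$ splits completely reduces us to the
hypotheses of Theorem \ref{main}. Take $m=\infty$, $\sigma$ trivial and $K$
small, so that $\Pi$ gives a point of $T/I$.

The $\rho$ in $\cP$ have finitely many inertial types, so they become semistable
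over one finite extension. By (a) and compactness, every finite quotient of a
lattice in $r_{l,\imath}(\Pi)|_{G_{F_v}}$ is a quotient of a lattice in a finite
sum of such $\rho$. Liu's theorem on limits of semistable representations with
bounded weights \cite{Liu} shows that $r_{l,\imath}(\Pi)|_{G_{F_v}}$ is de Rham.

By \cite{WE}, the determinants of de Rham representations of given weight and
type form a closed subscheme of $\operatorname{Spec}R_v[1/l]$, on which
$\tr\WD(\gamma)$ is a regular function for $\gamma\in W_{F_v}$. By
\cite[Proposition 3.11]{Ch2}, the function $\pi\mapsto\tr\rec^T(\pi)(\gamma)$
lies in the Bernstein centre. So (b) gives the Hodge--Tate numbers and the
equality of semisimplifications. As $\Pi_v$ is generic, $\rec^T(\Pi_v)$ has the
largest monodromy compatible with its semisimplification.
\end{proof}

From now on $F$ satisfies the hypotheses of Theorem \ref{main}. We put
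$g_v=[F_v:\Q_l]$, so that $g_v<g$.

\section{Some unitary Shimura varieties}\label{sec:shimura}

Fix an even integer $N_0\ge gn$ and a totally positive definite hermitian space
$V_0$ over $F$ of dimension $N_0$. For $0\le s\le n$ let $V_s$ be the sum of
$V_0$ and $s$ hyperbolic planes, and let $G_s/\Q$ be its group of unitary
similitudes with rational multiplier. With the CM type induced from $F_0$, we
obtain PEL Shimura varieties $Y_\cK$ over $F_0$, of dimension
$d_s=gs(N_0+s)$. Their cohomology is always taken over $\overline F$. We have
$G_s(\Q_l)=\Q_l^\times\times\prod_uGL(V_{s,u})$, where $u$ runs over the places
of $F$ above $v|_{F_0}$.

Fix a prime $p\notin S$ which splits completely in $F$. All levels $\cK$ will be
neat, factorisable, and hyperspecial at $p$. A \emph{coefficient system} is an
$\cO$-module $\cL$ of finite cardinality, with a smooth action of $\cK$ which is
trivial on $\cK_p$.

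The spherical Hecke algebra at $p$ and a fixed Frobenius element $\Frob$ above
$p$ act on the cohomology of $\cL$. We write their joint eigenvalues modulo $l$
as $(x,\lambda)$. Here $\lambda\in\Fl^\times$, and $x$ is a Satake parameter,
that is, a homomorphism from the cocharacter lattice of $G_{s,\Q_p}$ to
$\Fl^\times$, up to the Weyl group. Let $\cN_s$ be the finite set of Weyl
conjugates of the Newton cocharacters of the \emph{non-ordinary} strata modulo
$p$. We normalise these so that their slopes on $V_s$ lie in $[0,1]$.

\begin{prop}\label{vanish}
There is an integer $e\geq1$, independent of $s$, $\cK$ and $\cL$, with the
following property. If $(x,\lambda)$ occurs in $H^i_c(Y_\cK,\cL)$ with $i>d_s$,
or in $H^i(Y_\cK,\cL)$ with $i<d_s$, then
\begin{equation}\label{bad}
\lambda^e=x(e\nu)^{\pm1}\quad\text{for some }\nu\in\cN_s.
\end{equation}
\end{prop}

\begin{proof}
We take $e$ so divisible that $e$ and all the $e\nu$ are integral and divisible
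by $2(l-1)$. Then \eqref{bad} is insensitive to powers of $p^{1/2}$, and it is
preserved by duality. By Poincar\'e duality and the Hochschild--Serre spectral
sequence for $H^i$, it suffices to treat $H^i_c(Y_\cK,\Fl)$.

We use Mantovan's formula in the form proved by Hamann and Lee \cite{HL}; see
also \cite{Kos}, and \cite[\S8]{DHKZ} for the Weil group action. The complex
$R\Gamma_c(Y_\cK,\Fl)$ has a filtration, indexed by the Newton strata $b$ and
equivariant for the Hecke algebra at $p$ and the Weil group. Up to twists by
powers of $p^{1/2}$, its graded pieces are
\[R\Gamma_c(\cM_b,\Fl)\otimes^{\mathbb L}_{J_b}
R\Gamma_{c-\partial}(\mathrm{Ig}^b,\Fl)[2\dim\mathrm{Ig}^b].\]
Here $\cM_b$ is the Rapoport--Zink space of hyperspecial level, which has
dimension $d_s$, and $J_b$ is the group of self-quasi-isogenies of the framing
object. The second factor has admissible cohomology, in degrees at most
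$\dim\mathrm{Ig}^b$. The Hecke algebra and the Weil group act through the first
factor.

If $b$ is ordinary then $\dim\mathrm{Ig}^b=d_s$, and the graded piece lies in
degrees at most $d_s$. An admissible representation of $J_b$ is a union of
representations of finite length. So an eigenvalue $(x,\lambda)$ in degree
$i>d_s$ occurs in the cohomology of
$R\Gamma_c(\cM_b,\Fl)\otimes^{\mathbb L}_{J_b}\pi_b$, for some non-ordinary $b$
and some irreducible $\pi_b$.

Choose the framing object over a finite field $\mathbb F_{p^f}$ so that its
Frobenius endomorphism is the central element $z=(f\nu_b)(p)$ of $J_b$. This
gives a model of $\cM_b$, with its $J_b$-action, over $\Q_{p^f}$. The $f$-th
power of the Weil descent datum is the descent datum of this model composed
with $z^{\pm1}$ \cite[3.48--3.49]{RZ}. The Galois action given by the model on
$H^j_c(\cM_b,\Fl)$ has open stabilisers and commutes with $J_b$. These
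cohomology groups are finitely generated over $J_b$ (\cite[\S IX.3]{FS},
\cite{Kos}), so that action has finite image. Hence, for $e$ sufficiently
divisible in terms of the finitely many spaces $\cM_b$,
\[\lambda^e=\omega_{\pi_b}(z)^{\pm e/f}.\]

On the other hand, excursion operators commute with Hecke operators. As in
\cite{Kos}, it follows that $x$ is, up to duality and powers of $p^{1/2}$, the
value at Frobenius of the Fargues--Scholze parameter of $\pi_b$
\cite[Theorem IX.7.2]{FS}. These parameters are compatible with central
characters \cite[Theorem I.9.6]{FS}. Therefore
$\omega_{\pi_b}(z)^{e/f}=x(e\nu)^{\pm1}$ for a conjugate $\nu$ of $\nu_b$.
\end{proof}

Fix such an $e$. We call $(x,\lambda)$ \emph{good} if it does not satisfy
\eqref{bad}. A superscript $\good$ denotes the direct summand supported at good
eigenvalues.

We next recall the structure of the minimal compactification
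$j:Y_\cK\hookrightarrow Y_\cK^*$. It has strata
$i_k:Y^{(k)}_\cK\hookrightarrow Y^*_\cK$ of dimension $d_{s-k}$, for
$0\le k\le s$. Here $Y^{(0)}=Y$, and the union $Y^{(\ge k)}$ is closed. For
$k\ge1$ let $P_k$ be the stabiliser of an isotropic subspace $W\subset V_s$ of
dimension $k$, and $R_k$ its unipotent radical. The actions on $V_s/W^\perp$ and
$W^\perp/W$ identify $P_k/R_k$ with $\Res_{F/\Q}GL_k\times G_{s-k}$.

Pink's theorem \cite[Theorem 4.2.1]{Pink} gives the following description, over
$F_0$ and compatibly with change of level. The stratum $Y^{(k)}_\cK$ is a
disjoint union of pieces indexed by
$\gamma\in P_k(\A^\infty)\backslash G_s(\A^\infty)/\cK$. The piece indexed by
$\gamma$ is finite \'etale over the Shimura variety for $G_{s-k}$ whose level
$\cK_\gamma$ is the image of $\gamma\cK\gamma^{-1}\cap P_k(\A^\infty)$. The
direct image there of $i_k^*R^bj_*\cL$ is the coefficient system
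$H^b(Z_\gamma,\cL)$. Here the link $Z_\gamma$ is the locally symmetric space for
$\Res_{F/\Q}GL_k\ltimes R_k$ of the level cut out by $\gamma\cK\gamma^{-1}$. It
is a bundle of compact nilmanifolds over a manifold of dimension $gk^2-1$. The
Hecke algebra at $p$ acts through the constant term map to the Levi subgroup,
whose factor $GL_k$ acts on the coefficient system. Verdier duality gives a
similar description, up to Tate twist, of the cohomology sheaves of
$i_k^!j_!\cL$.

The inclusion of $G_{s-k}$ in the Levi subgroup only adds slopes $0$ and $1$,
so it maps $\cN_{s-k}$ into $\cN_s$. A good eigenvalue for $G_s$ therefore comes
only from good eigenvalues for $G_{s-k}$. So for any cohomology sheaf $\cF$ of
$i_k^*Rj_*\cL$ or $i_k^!j_!\cL$, Proposition \ref{vanish} gives
\begin{equation}\label{strata}
H^i_c(Y^{(k)}_\cK,\cF)^\good=0\ \ (i>d_{s-k}),\qquad
H^i(Y^{(k)}_\cK,\cF)^\good=0\ \ (i<d_{s-k}).
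\end{equation}

Now fix the level away from $l$. If $H\subset\cK_l$ is a closed subgroup, a
subscript $H$ indicates the direct limit of cohomology over the open subgroups
of $\cK_l$ containing $H$. Since $P_k(\Q_l)\backslash G_s(\Q_l)$ is compact, the
vanishing of such a limit on a stratum can be checked one $\gamma$ at a time.

We call $H$ \emph{thin} if it lies in the factor $GL(V_{s,v})$ and acts
trivially on a subspace or a quotient of $V_{s,v}$ of dimension at least
$\dim V_s-n$. This property passes to conjugates, and to the image of
$H\cap P_k(\Q_l)$ in $G_{s-k}(\Q_l)$.

\begin{prop}\label{middle}
If $H$ is thin, then $H^i(Y_H,\cL)^\good=0$ for $i\ne d_s$, and the map
$H^{d_s}_c(Y_H,\cL)^\good\to H^{d_s}(Y_H,\cL)^\good$ is surjective.
\end{prop}

\begin{proof}
Put $N=\dim V_s$ and let $1\le k\le s$. We claim that a thin subgroup meets
$R_k(\Q_l)$ in dimension at most $g_vk(N-2k+n)$. By duality we may suppose that
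its Lie algebra maps $V_{s,v}$ into a subspace $W'$ of dimension $n$. An element
of the Lie algebra of the intersection induces a map $W_v^\perp/W_v\to W_v$. If
this vanishes, the element is a map $V_{s,v}/W_v^\perp\to W'$. These two spaces
of maps have $F_v$-dimensions $k(N-2k)$ and $kn$, which proves the claim.

The cohomology of $\cL$ on a fibre of $Z_\gamma$ is the continuous cohomology
of a compact open subgroup of $R_k(\A^\infty)$. In the limit it vanishes above
the dimension just bounded. Thus the limit of $H^b(Z_\gamma,\cL)$ vanishes
unless
\begin{equation}\label{link}
b\le gk^2-1+g_vk(N-2k+n)<gk(N-k)=d_s-d_{s-k}.
\end{equation}
The strict inequality holds because $g_v\le g-1$ and $N-2k\ge N_0\ge g_vn$.

Combining \eqref{link} with \eqref{strata}, we find that
$H^i_c(Y_H^{(k)},Rj_*\cL)^\good=0$ for $i\ge d_s$ and $k\ge1$. The same then
holds for the whole boundary. So $H_c^i(Y_H,\cL)^\good\to H^i(Y_H,\cL)^\good$ is
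surjective for $i\geq d_s$. Now apply Proposition \ref{vanish}.
\end{proof}

From now on $s=n$. We write $G$, $V$, $d$, $P$ for $G_n$, $V_n$, $d_n$, $P_n$.
We put $N=N_0+2n$, and let $W$ be the isotropic subspace stabilised by $P$. Let
$\cX_\cK$ be the stratum of the Borel--Serre boundary attached to $P$. It is an
oriented manifold of dimension $2d-1$, whose closure is the preimage of the
finite set $Y^{(n)}_\cK$. Proper base change and duality give a Hecke-equivariant
isomorphism
\[H_c^{i-1}(\cX_\cK,\cL)\cong H^i_{Y^{(n)}}(Y^*_\cK,j_!\cL).\]
We use it to let $\Frob$ act on the left side. The Shimura cocharacter of $G_0$
is central. So by Pink's theorem and the reciprocity law, $\Frob$ acts here as a
power of $p$ times the Hecke operator of a central element of $G_0(\Q_p)$.

\begin{prop}\label{inject}
If $H$ is thin, then the natural map
$H_c^{i-1}(\cX_H,\cL)^\good\to H^i_c(Y_H,\cL)^\good$ is injective for all $i$.
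\end{prop}

\begin{proof}
Put $B_k=H^*_{Y^{(\ge k)}}(Y^*_H,j_!\cL)^\good$ and $C_k=i_k^!j_!\cL$. We must
show that $B_n\to B_0$ is injective. There are long exact sequences
\[\cdots\to B_{k+1}\to B_k\to H^*(Y_H^{(k)},C_k)^\good\to\cdots,\]
and the map
\begin{equation}\label{forget}
H^*_c(Y^{(k)}_H,C_k)^\good\to H^*(Y^{(k)}_H,C_k)^\good
\end{equation}
factors through $B_k$. It suffices to show that \eqref{forget} is surjective,
for then every $B_{k+1}\to B_k$ is injective.

Let $\cF^b$ be the cohomology sheaves of $C_k$, and put $d'=d_{n-k}$. For each
$\gamma$, the $l$-components of the levels $\cK_\gamma$ shrink to a thin
subgroup. We apply Proposition \ref{middle} for $G_{n-k}$ to the sheaves $\cF^b$
from each finite level. It shows that $H^i(Y^{(k)}_H,\cF^b)^\good$ vanishes for
$i\ne d'$, and is a quotient of $H^{d'}_c(Y^{(k)}_H,\cF^b)^\good$ for $i=d'$.
Hence the target of \eqref{forget} in degree $d'+b$ is
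$H^{d'}(Y^{(k)}_H,\cF^b)^\good$. By \eqref{strata}, no differential leaves
$H^{d'}_c(Y^{(k)}_H,\cF^b)^\good$ in the spectral sequence for the source. This
group therefore maps to the source, and from there onto the target.
\end{proof}

\section{The ordinary, conjugate self-dual case}

Fix $m<\infty$ and put $\cL=\cV_v/l^m$. Choose a basis of $V_v$, adapted to the
Levi decomposition of $P$, whose last $N-n$ vectors span $W_v^\perp$. Then the
factor $GL_n(F_v)$ of the Levi subgroup is the upper left block of $GL_N(F_v)$.
Let $Q\subset GL_N(F_v)$ be the upper triangular parabolic subgroup of type
$(n,N-n)$, with unipotent radical $N_Q$. At $v$, the group $P$ lies in the
opposite parabolic $\overline Q$. Put $\alpha=\operatorname{diag}(l1_n,1_{N-n})$.

For $c'\ge c\gg0$, let $\cK(c,c')$ have fixed level away from $l$, hyperspecial
outside $S$. Let its component in $GL_N(F_v)$ be
\[\left\{\begin{pmatrix}h_1&h_2\\h_3&h_4\end{pmatrix}\in GL_N(\cO_{F_v}):
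h_1\in K_v,\ h_3\equiv0\bmod l^{c'},\ h_4\equiv1\bmod l^{c}\right\},\]
and let it be the principal congruence subgroup of level $l^c$ in the other
factors of $G(\Q_l)$. It acts on $\cL$ and on $\sigma$ through $h_1$. The
$l$-components of the $\cK(c,c)$ shrink to the thin subgroup
$H=K_v\ltimes N_Q(\cO_{F_v})$.

Let $\cH^+\subset\cH(\cV_v)$ consist of the functions supported on integral
matrices. Such matrices are positive for $\cK(c,c')$ in the sense of
\cite[\S6]{BK}. So $\cH^+$ acts on the cohomology of $\cL$ by the corresponding
double cosets, compatibly with restriction to smaller levels. The operator $U$
acts by the double coset of $\alpha$. A superscript $\ord$ denotes the largest
summand on which $U$ is invertible. On it we have an action of
$\cH(\cV_v)=\cH^+[U^{-1}]$, and so of $\gz$.

Let $\widetilde\T$ be the spherical Hecke algebra of the unitary group of $V$ at
the primes outside $S$ which split in $F_0$. For a place $u$ of $F$ above such a
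prime, let $\widetilde P_u(X)\in\widetilde\T[X]$ be the Hecke polynomial of
degree $N$. Choose an integer $a'\ge\max_\tau a_{\tau,1}$. Let $\widetilde\Xi$
be the algebraic representation of $G$ with highest weight
$(a',\dots,a',a_{\tau,1},\dots,a_{\tau,n})$ at each $\tau:F_v\hookrightarrow\Ql$,
and trivial on the other factors.

\begin{lem}\label{classical}
Let $\widetilde\pi$ be a discrete automorphic representation of $G$, unramified
outside $S$ and cohomological for $\widetilde\Xi$. There is a semisimple
$r:G_{F,S}\to GL_N(\Ql)$ whose Frobenius polynomials are the values of the
$\widetilde P_u$ on $\widetilde\pi$.

Let $\cJ$ be the summand of the twisted Jacquet module
$\delta_Q^{-1}\otimes(\widetilde\pi_v)_{N_Q}$ on which the eigenvalues of
$l^{-|a|}\alpha$ are units. If $(\cJ\otimes\sigma)^{K_v}\ne0$, then there is a
pair $(\rho,\pi)\in\cP$ such that $\rho\subset r|_{G_{F_v}}$, and each
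$z\in\gz$ acts on $(\cJ\otimes\sigma)^{K_v}$ by the scalar $z(\pi)$.
\end{lem}

\begin{proof}
By \cite[Theorem A.1]{Shin}, $\widetilde\pi$ has a base change whose component
on $GL_N(\A_F)$ is an isobaric sum of conjugate self-dual discrete
representations. It is compatible with $\widetilde\pi$ at the unramified primes
and at all primes split in $F_0$, and has the expected infinitesimal character.
Its cuspidal constituents are twists of regular algebraic conjugate self-dual
representations. Applying \cite{BLGGT} and \cite{Car} to them gives $r$, as in
\cite[\S2.3]{ACC}. It is de Rham at $v$, its Hodge--Tate numbers are distinct,
the $n$ smallest are the $a_{\tau,i}+n-i$, and
$\WD(r|_{G_{F_v}})^{\Fss}\cong\rec^T(\widetilde\pi_v)$.

Let $s_1\le\dots\le s_N$ be the $l$-adic valuations of the eigenvalues of $\Phi$
on this Weil--Deligne representation. Let $t_i$ be the sum over $\tau$ of the
$i$-th smallest Hodge--Tate number. Weak admissibility gives
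$s_1+\dots+s_i\ge t_1+\dots+t_i$ for all $i$.

Let $\pi\boxtimes\pi'$ be any irreducible subquotient of $\cJ$. Up to
semisimplification, $\rec^T(\pi)$ is a summand of $\rec^T(\widetilde\pi_v)$.
Since $l^{-|a|}\omega_\pi(l)$ is a unit, its $n$ slopes add up to
$t_1+\dots+t_n$. They are therefore $s_1,\dots,s_n$, and the inequalities for
$i=n\pm1$ give $s_n\le t_n<t_{n+1}\le s_{n+1}$. The part of the filtered module
of slope at most $s_n$ is stable under monodromy and descent data. Its Newton
number is the least possible Hodge number in rank $n$. So it is weakly
admissible, and has the $n$ smallest Hodge--Tate numbers for each $\tau$. It
defines a subrepresentation $\rho\subset r|_{G_{F_v}}$.

Write $\widetilde\pi_v$ as the Langlands quotient of a product of essentially
square integrable representations, attached to segments. By the geometric
lemma, the Jacquet module of this product has a filtration indexed by the ways
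of cutting each segment in two. Only one way gives the first block the slopes
$s_1,\dots,s_n$. So, as a representation of $GL_n(F_v)$, $\cJ$ is a subquotient
of a multiple of one product $\delta_1\times\dots\times\delta_h$ of essentially
square integrable representations, whose Langlands parameter, in the
normalisation $\rec^T$, is $\WD(\rho)^{\Fss}$. The Bernstein centre acts on this
product by scalars. Every irreducible subquotient $\pi$ of it satisfies
$\WD(\rho)^{\Fss}\prec\rec^T(\pi)$, by \cite[Theorem 7.1]{Zel} and the
Zelevinsky involution. Choose one with $(\pi\otimes\sigma)^{K_v}\neq0$.
\end{proof}

\begin{prop}\label{lift}
The action of $\widetilde\T\otimes\gz$ on
$H_c^*(Y_{\cK(c,c)},\cL)^{\good,\ord}$ factors through a quotient $B$ which is
reduced, finite and flat over $\cO$, and has the following property. For each
$y:B\to\Ql$ there are a representation $r_y$ of $G_{F,S}$ with Frobenius
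polynomials $y(\widetilde P_u)$, and a pair $(\rho_y,\pi_y)\in\cP$, such that
$\rho_y\subset r_y|_{G_{F_v}}$ and $y(z)=z(\pi_y)$ for $z\in\gz$.
\end{prop}

\begin{proof}
Write $H^d_!$ for the image of $H^d_c$ in $H^d$. We first claim that, for all
large $c'$, an operator which kills $H^d_!(Y_{\cK(c',c')},\cL)^{\good,\ord}$
also kills $H^*_c(Y_{\cK(c,c)},\cL)^{\good,\ord}$.

Put $\cK^-(c,c')=\alpha^{c'}\cK(c,c')\alpha^{-c'}$, so that the congruence
modulo $l^{c'}$ is now on $h_2$. At these levels we use the transposed Hecke
operators, and take ordinary parts for the transpose of $U$. Poincar\'e duality
and conjugation identify the duals of the two modules in the claim with
\[H^d_!(Y_{\cK^-(c',c')},\cL^\vee)^{\good,\ord}\quad\text{and}\quad
H^*(Y_{\cK^-(c,c)},\cL^\vee)^{\good,\ord}.\]
Ordinary cohomology of level $\cK^-(c,c')$ is independent of $c'$ under
restriction, because the transpose of $U$ at level $c'+1$ factors through level
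$c'$. Moreover $\cK^-(c',c')$ is normal in $\cK^-(c,c')$. Let $\Delta$ be the
inverse limit of the quotients.

The $l$-components of the $\cK^-(c',c')$ shrink to a thin subgroup $H^-$. By
Proposition \ref{middle}, the limit of the Hochschild--Serre spectral sequences
degenerates to a Hecke-equivariant isomorphism
\[H^{d+i}(Y_{\cK^-(c,c)},\cL^\vee)^{\good,\ord}\cong
H^i\big(\Delta,H^d(Y_{H^-},\cL^\vee)^{\good,\ord}\big).\]
By the same proposition, the coefficient module on the right is the increasing
union of the images of the $H^d_!(Y_{\cK^-(c',c')},\cL^\vee)^{\good,\ord}$. The
left side is finite and vanishes for large $i$, so it comes from one of these
images. This proves the claim.

We now lift the coefficients. Write
$\widetilde\Xi=\bigoplus_{i\ge0}\widetilde\Xi_i$, where $l^{-|a|}\alpha$ acts on
$\widetilde\Xi_i$ by $l^i$. The group $N_Q$ raises the index $i$, and
$\widetilde\Xi_0$ is $\Xi_a$ times a character of the second block. Choose
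lattices $\Lambda_i\subset\widetilde\Xi_i\otimes\sigma$, stable under
$K_v\times GL_{N-n}(\cO_{F_v})$, with $\Lambda_0=\cV_v$. After replacing
$\Lambda_i$ by $l^{-hi}\Lambda_i$ for a large $h$, the lattice
$\Lambda=\bigoplus\Lambda_i$ is stable under $N_Q(\cO_{F_v})$. For large $c'$ it
is stable under $\cK'=\cK(c',c')$, and the projection $\Lambda/l^m\to\cL$ is
equivariant.

The operator $U$, defined using $l^{-|a|}\alpha$, is integral on $\Lambda$. So
is $zU^h$ for $z\in\gz$ and $h$ large. Also $U$ acts nilpotently on the
cohomology of the kernel of $\Lambda/l^m\to\cL$. Hence this map induces
$\widetilde\T\otimes\gz$-isomorphisms on ordinary cohomology, with or without
compact supports.

By Proposition \ref{vanish}, $H^{d+1}_c(Y_{\cK'},\Lambda)^\good=0$ and
$H^d(Y_{\cK'},\Lambda)^\good$ is torsion free. So
$H^d_!(Y_{\cK'},\cL)^{\good,\ord}$ is a quotient of the torsion free module
$H^d_!(Y_{\cK'},\Lambda)^{\good,\ord}$. Let $B$ be the image of
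$\widetilde\T\otimes\gz$ in the endomorphisms of the latter.

Interior cohomology in characteristic zero is a direct sum of modules
$(\widetilde\pi^\infty\otimes\sigma)^{\cK'}$, with $\widetilde\pi$ as in Lemma
\ref{classical}. By Jacquet's lemma, the ordinary part of the factor at $v$
embeds in $(\cJ\otimes\sigma)^{K_v}$, equivariantly for $\cH^+$
\cite[\S7]{BK}. Lemma \ref{classical} now shows that $B$ is reduced and has the
stated property.
\end{proof}

\section{The general case}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Reductions.} Poincar\'e duality replaces $\cV$ by its dual and $D$ by
$D^\vee\otimes\epsilon_l^{1-n}$. It replaces $(\rho,\pi)\in\cP$ by
$(\rho^\vee\otimes\epsilon_l^{1-n},\pi^\vee)$. So it suffices to treat $H^*_c$.
We may assume $m<\infty$, since for $m=\infty$ we can intersect the ideals
obtained for finite $m$. We localise at a maximal ideal $\gm$ of $T$, with
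semisimple residual representation $\overline\rho$. We may enlarge $\cO$. We may
also enlarge $S$, because by Chebotarev's theorem $T/I_0$ is generated by $\gz$
and the Hecke operators outside any finite set.

Choose $p$ and $e$ as in Section \ref{sec:shimura}, with $G$ unramified outside
$S$. Let $\mu\subset\Fl^\times$ be a finite subgroup containing $p^{1/2}$,
$U\bmod\gm$, and all eigenvalues of elements of $\overline\rho(G_F)$. Choose a
prime $q>\max(l,\#\mu,2gne)$. Choose a Dirichlet character of order $q$ which is
unramified and nontrivial at both $p$ and $l$. Let $\chi$ be its restriction to
$G_F$, and add its ramified primes to $S$. Put $t=\chi(\Frob_u)$ for $u|p$, and
$t'=\chi(\Phi)$. Both have order $q$.

Choose a neat principal congruence level for $G$ away from $l$, hyperspecial
outside $S$ and adapted to the Levi decomposition of $P$. We take it so small
that its intersection $K'$ with $GL_n(\A_F^{\infty,l})$ is a normal subgroup of
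$K^l$ killed by $\chi\circ\det$. Put
\[\widetilde H=\varinjlim_{K''}H^*_c(X_{K'K''K_v},\cL),\]
where $K''$ runs over the open subgroups of $\prod_{u|l,u\ne v}K_u$.

Apply the Hochschild--Serre spectral sequence for the profinite group
$K/K'K_v$. It gives each $H^i_c(X_K,\cV/l^m)_\gm$ a filtration with at most
$gn^2$ steps. The graded pieces are finite, so they are all killed by the
annihilator of one finite Hecke-stable submodule $M\subset\widetilde H_\gm$,
namely the image of the cohomology at some finite level. By Scholze's theorem,
it is therefore enough to prove the following statement.
\begin{quote}
If $A$ is a nonzero quotient of the image of $\T^S\otimes\gz$ in
$\operatorname{End}(M)$ over which the determinant $D$ exists, then $D$
satisfies (a), (b) and (c).
\end{quote}

Multiplication by $\chi\circ\det$ is an automorphism of $\widetilde H$ which
twists $D$ and the action of $\gz$ by $\chi$. The set $\cP$ is stable under
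unramified twists of finite order. So we may replace $M$, $\gm$ and
$\overline\rho$ by their twists. Write $[\beta]$ for the $q$-primary component
of $\beta\in\Fl^\times$. We then have:
\begin{itemize}
\item $[\beta]=t$ for each eigenvalue $\beta$ of $\overline\rho(\Frob_u)$ with
$u|p$;
\item $[\beta]=t'$ for each eigenvalue $\beta$ of $\overline\rho(\Phi)$;
\item $[U\bmod\gm]=(t')^n$.
\end{itemize}

\emph{Passage to the unitary group.} Let $C$ be the complex of smooth
$\cO/l^m$-representations which computes the compactly supported cohomology of
the spaces for $GL_n$, of level $K'$ away from $l$ and infinite level at $l$.
Let $C_0$ be the analogous space of locally constant functions for $G_0$. The
nilmanifold fibres of $\cX$ are compact, and become acyclic at infinite level at
$l$. So the analogous complex for $\cX$ has the direct summand
\[\Ind_{P(\Q_l)}^{G(\Q_l)}(C\otimes C_0),\]
given by the identity double coset away from $l$. The induction is
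unnormalised, and the Hecke operators outside $S$ act through the constant term
map. (This is the calculation of \cite[\S5.4]{ACC} and \cite[\S4.1]{CN}, with
compact supports.)

By induction in stages, this summand is $\Ind_{\overline Q}^{GL_N(F_v)}C'$,
where $C'$ is obtained from $C\otimes C_0$ by inducing in factors which commute
with $GL_n(F_v)$. The constant functions in $C_0$, and a continuous section of
the flag variety in those factors, give a map $C\to C'$. It commutes with
$GL_n(F_v)$ and the Hecke operators outside $S$, and it is split as a map of
$K_v$-complexes.

Now send $\xi\in C'$ to the function supported on $\overline QN_Q(\cO_{F_v})$
which equals $\xi$ on $N_Q(\cO_{F_v})$. This intertwines the action of an
integral matrix in $GL_n(F_v)$ with its Hecke action on
$N_Q(\cO_{F_v})$-invariants. Evaluation at $1$ is a $K_v$-equivariant left
inverse. Tensoring with $\cL$ and taking cohomology, we obtain an injection
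\[M\hookrightarrow H^*_c(\cX_H,\cL).\]
It is equivariant for $\gz\cap\cH^+$. Outside $S$, the Hecke algebra of $G$ acts
on $M$ through that of the Levi subgroup, with $G_0$ acting as on its trivial
representation.

We claim that $M$ lies in the good part. Let $(x,\lambda)$ be an eigenvalue in
which $M$ has a nonzero component. Since $G_0$ acts trivially, $\lambda$ is a
power of $p$, and so $\lambda^e=1$. For $\nu\in\cN_n$, let $s(\nu)$ be the sum
of the $2gn$ slopes of $\nu$ on $(V/W^\perp)\otimes\Q_p$. Then
$[x(e\nu)]=t^{es(\nu)}$, and $0\le es(\nu)\le2gne<q$.

Suppose that $s(\nu)=0$. Then at every place of $F$ above $p$ the slope $0$
occurs at least $n$ times. By the polarisation, so does the slope $1$. The
slopes at a place add up to $n$ or $N-n$, so the remaining $N_0$ slopes are all
$0$ or all $1$. Thus $\nu$ is ordinary, a contradiction. Hence $x(e\nu)\ne1$ for
all $\nu\in\cN_n$, which proves the claim.

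By Proposition \ref{inject}, $M$ embeds in $H^*_c(Y_H,\cL)^\good$. It is finite
and $U$ is invertible on it, so it is a subquotient of
$H_c^*(Y_{\cK(c,c)},\cL)^{\good,\ord}$ for some $c$. Proposition \ref{lift}
gives a homomorphism $\phi:B\to A$ compatible with $\gz$. We replace $B$ by the
local factor through which $\phi$ factors. By Chebotarev's theorem the $r_y$
define an $N$-dimensional determinant $\widetilde D$ over $B$, and the formula
for the constant term of $\widetilde P_u$ gives
\[\phi\circ\widetilde D=DD',\qquad
D'=(D^{c,\vee}\otimes\epsilon_l^{1-N})\prod_{i=n}^{N-n-1}\epsilon_l^{-i}.\]

\emph{Separating $D$ from $D'$.} The residual eigenvalues of $\Phi$ have
$q$-primary component $t'$ for $D$, and $1$ or $(t')^{-1}$ for $D'$. By Hensel's
lemma $\widetilde D(X-\Phi)=f_1f_2$, with $f_1,f_2\in B[X]$ monic and coprime,
$\phi(f_1)=D(X-\Phi)$ and $\phi(f_2)=D'(X-\Phi)$. Let $\theta\in B[\Phi]$ be the
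value at $\Phi$ of a polynomial congruent to $1$ modulo $f_1$ and to $0$ modulo
$f_2$. By the Cayley--Hamilton relations, $1-\theta$ maps into $\ker D$ and
$\theta$ maps into $\ker D'$. Therefore
\begin{equation}\label{factor}
\phi\big(\widetilde D(\xi\theta+1-\theta)\big)=D(\xi)
\end{equation}
for $\xi\in B[[G_{F,S}]]$, as an identity of polynomial laws. In particular
$\phi$ is surjective.

For each $y$, \eqref{det} gives $\det\rho_y(\Phi)=y(U)$, whose reduction has
$q$-primary component $(t')^n$. Since $q>2n$, all $n$ residual eigenvalues of
$\rho_y(\Phi)$ must have $q$-primary component $t'$. Hence $r_y(\theta)$ is a
projector onto $\rho_y$.

It follows that $\xi\mapsto\widetilde D(\xi\theta+1-\theta)$ is an
$n$-dimensional determinant of $G_{F_v}$ over $B$, which specialises to
$\det\rho_y$ at each $y$. By \eqref{factor} it lifts $D|_{G_{F_v}}$. So
$R_v\otimes\gz\to A$ factors through $B$. As $B$ is reduced and flat over $\cO$,
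this proves (b).

If $\xi\in\cO[[G_{F_v}]]$ kills every $\rho_y$, then $r_y(\xi\theta)=0$ for all
$y$. By \eqref{factor},
$D(1+\xi'\xi)=\phi(\widetilde D(1+\xi'\xi\theta))=1$ for all $\xi'$. This proves
(a).

Finally suppose that $\overline\rho$ is absolutely irreducible. Let $\cE$ be the
image of $B[[G_{F,S}]]$ in $\prod_y\operatorname{End}(r_y)$. By
\cite[Lemma 2.4]{Ch1}, $\theta\cE\theta$ carries an $n$-dimensional
Cayley--Hamilton determinant. By \eqref{factor}, its reduction is split and
absolutely irreducible. So $\theta\cE\theta\cong M_n(B)$ by
\cite[Theorem 2.22]{Ch1}. Since each $\rho_y$ is a subrepresentation,
$\gamma\mapsto\theta\gamma\theta$ is a homomorphism
$\rho_B:G_{F_v}\to GL_n(B)$. It specialises to $\rho_y$ at $y$.

The argument for (a) shows that the kernel of $B[[G_{F,S}]]\to\cE$ maps into
$\ker D=\ker\rho_A$. As $\rho_A(\theta)=1$, the representation $\rho_A$ induces
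a unital homomorphism $M_n(B)\to M_n(A)$ over $\phi$. Such a homomorphism is
conjugate to the entrywise one, and the conjugating matrix lifts to $GL_n(B)$.
Thus $\rho_A|_{G_{F_v}}$ lifts to the reduced flat algebra $B$, and every
specialisation of the lift occurs in $\cP$. This proves (c).
\end{proof}

\end{document}
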